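\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tM}{\widetilde M}
\newcommand{\tw}{\widetilde\omega}

\begin{document}

\title{Knotted symplectic balls of arbitrarily small capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that small symplectic balls in a closed symplectic manifold need not be isotopic. For each $n\ge 4$ there are projective manifolds of real dimension $2n$ in which the space of symplectic embeddings of a ball has infinitely many path components for a dense, and even residual, set of capacities between zero and the Gromov width.
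\end{abstract}

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. The closed ball of capacity $c$ is
$$B(c)=\{z\in\CC^n \mid \pi|z|^2\le c\},$$
with its standard symplectic form. We write $\Emb(c,M)$ for the space of symplectic embeddings $B(c)\to M$ with the $C^\infty$ topology, and call two embeddings isotopic if they lie in the same path component. Equivalently, they differ by a Hamiltonian diffeomorphism of $M$. The space is nonempty when $c$ is less than the Gromov width $w(M)$.

Any two embeddings become isotopic when restricted to a small enough ball, whose size depends on the embeddings. A long-standing problem asks whether the size can be chosen in advance.

\begin{question}\label{small}
Is there always a $c_0=c_0(M,\omega)>0$ such that $\Emb(c,M)$ is path connected for all $c<c_0$?
\end{question}

The problem arises as soon as one asks whether a small symplectic blow-up is well defined; see \cite{MS} and \cite{Sa} for background. In dimension $4$ there are strong positive results, due to Lalonde \cite{La}, Biran \cite{Bi} and McDuff. They include the following.

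\begin{theorem}(McDuff \cite{M98})
If $M$ is a rational or ruled symplectic $4$-manifold, then $\Emb(c,M)$ is path connected for every $c<w(M)$.
\end{theorem}

In higher dimensions Entov and Verbitsky \cite{EV} have uniqueness results for embeddings of K\"ahler type. In the opposite direction, the camel theorem, see \cite{MT}, gives nonisotopic balls in an open manifold, but its obstruction disappears once the balls are smaller than the hole. The general expectation has been that small balls behave like points. Anjos, K\k{e}dra and Pinsonnault \cite{AKP} discuss this expectation for $4$-manifolds, and describe it as open even for a single ball.

We answer Question \ref{small} in the negative in every dimension $2n\ge8$. Let $d\ge0$ be the generator of the subgroup $c_1(H_2(M;\ZZ))\subset\ZZ$.

\begin{theorem}\label{main}
Let $(M,\omega)$ be closed and simply connected, of dimension $2n\ge8$, with $b_3(M)>0$. Suppose that $c_1$ and $[\omega]$ are linearly independent in $H^2(M;\RR)$ and that $\gcd(d,n-1)\le2$. Then $\Emb(c,M)$ has infinitely many path components for all $c$ in a residual subset of $(0,w(M))$. In particular this happens for arbitrarily small $c$.
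\end{theorem}

The source of the components is a statement about particular capacities.

\begin{theorem}\label{resonant}
Let $(M,\omega)$ be closed and simply connected, of dimension $2n\ge8$, with $b_3(M)>0$, and let $0<c<w(M)$. Suppose that a class $A\in H_2(M;\ZZ)$ and an integer $N\ge1$ satisfy
\begin{equation}\label{res}
\omega(A)=Nc,\qquad c_1(A)=(n-1)(N-1)+2.
\end{equation}
Then $\Emb(c,M)$ has infinitely many path components.
\end{theorem}

We do not assume that $A$ is represented by a holomorphic curve. Condition \eqref{res} is purely numerical, and this is why it can hold for a dense set of capacities in one fixed manifold. Here is an example.

\begin{corollary}\label{quintic}
Let $Q\subset\CC P^4$ be a smooth quintic and $M=Q\times(\CC P^1)^{n-3}$, $n\ge4$. Give $M$ the product of the Fubini--Study forms for which lines have area $1$. Then $\Emb(c,M)$ has infinitely many path components for every rational $c\in(0,w(M))$ with odd denominator, and also for a residual set of $c\in(0,w(M))$.
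\end{corollary}

Our argument does not decide Question \ref{small} in dimensions $4$ and $6$, or for monotone manifolds such as $\CC P^n$. It distinguishes embeddings up to isotopy, and we make no claim about the symplectomorphism types of the corresponding blow-ups.

\vspace{0.2in}

{\bf Outline of the paper.}

Blow up a ball of capacity $c$, and let $e$ be the class of a line in the exceptional divisor $E$. Condition \eqref{res} says that $\beta=A-Ne$ has area zero and that holomorphic spheres in class $\beta$ have index zero. If we shrink the ball, move it, and let it grow back to capacity $c$, then such spheres can exist at intermediate times only, and they sweep out a $3$-cycle. In section \ref{paths} we show that the homology class of this cycle is determined by the isotopy class of the final ball. Counts of this kind, for families of forms with varying cohomology class, were used by Buse \cite{Bu}; see also L\^e and Ono \cite{LO}.

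Section \ref{twist} realizes infinitely many values of the count by twisting the symplectic form near an isotropic $S^2\times S^1$. The twist is built from the deformation of the total space of ${\mathcal O}(-2)$ which destroys the zero section. This deformation goes back to Atiyah \cite{At}, and Kronheimer \cite{Kr} used it to construct nontrivial families of symplectic forms. The closest precedent for our twist is McDuff's construction \cite{M87} of nonisotopic forms on $S^2\times S^2\times T^2$. Two further features are needed here. Our twist is supported in an arbitrarily thin neighborhood of $S^2\times S^1$, and it keeps $E$ symplectic although $E$ crosses this neighborhood $N$ times. When $n\ge4$ the manifold $S^2\times S^1$ is subcritical, and so Gromov's $h$-principle lets us place it with its sphere in the class $\beta$.

The theorems and the corollary are deduced in section \ref{final}.

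\section{Paths of balls.}\label{paths}

From now on $M$ is closed and simply connected and $n\ge4$. By a \emph{ball} we mean a symplectic embedding into $M$ of some $B(c)$, together with a germ of a symplectic extension to a neighborhood of $B(c)$. Every element of $\Emb(c,M)$ has such an extension. Families of balls are smooth, extensions included, and their capacities may vary.

\subsection{Blowing up and down.}

We recall the blow-up from \cite{MP} and \cite{MS}, section 7.1. On the tautological bundle ${\mathcal L}\subset\CC^n\times\CC P^{n-1}$ let $\rho_c$ be the restriction of $\omega_{\rm std}\oplus c\,\omega_{FS}$, where $\omega_{FS}$ gives a line area $1$. A radial map, depending smoothly on $c$, identifies the complement of the zero section in $({\mathcal L},\rho_c)$ with $\CC^n\setminus B(c)$. Given a ball $\phi$ of capacity $c$, we remove $\phi(B(c))$ and use this map to glue in a neighborhood of the zero section. The result $(\tM,\tw)$ contains the zero section as its exceptional divisor $E$. A family of balls gives a smooth fiber bundle of blow-ups.

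The complement $\tM\setminus E=M\setminus\phi(B(c))$ is simply connected. We have $H_2(\tM)=H_2(M)\oplus\ZZ e$ and $H_3(\tM)=H_3(\tM\setminus E)=H_3(M)$, and
$$\tw(e)=c,\qquad c_1(e)=n-1,\qquad e\cdot E=-1.$$

The next lemma is the usual passage from deformations of $\tw$ to paths of balls, compare \cite{MP}.

\begin{lemma}\label{down}
Let $\omega_t$, $0\le t\le1$, be a smooth path of symplectic forms on $\tM$ with $\omega_0=\tw$. Suppose that each $\omega_t$ is nondegenerate on $E$ and that $[\omega_t]-[\tw]$ is a multiple of the Poincar\'e dual of $E$. Then there is a path of balls $\phi_t$ of capacity $c(t)=\omega_t(e)$, with $\phi_0=\phi$, whose family of blow-ups is isomorphic to $(\tM,\omega_t)$ by an isomorphism which is the identity at $t=0$.
\end{lemma}

\begin{proof}
Since $\omega_t|_E$ is symplectic, $c(t)$ never vanishes, and so it is positive. The forms $c(t)^{-1}\omega_t|_E$ are cohomologous, so Moser's theorem identifies $(E,\omega_t)$ with $(\CC P^{n-1},c(t)\omega_{FS})$, smoothly in $t$. The identification of the symplectic normal bundle with ${\mathcal L}$ at $t=0$ extends over the interval. Hence the symplectic neighborhood theorem with a parameter gives symplectic embeddings into $(\tM,\omega_t)$ of a neighborhood of the zero section in $({\mathcal L},\rho_{c(t)})$, starting with the given one.

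Use these embeddings to replace $E$ by $B(c(t))$. We get a smooth family of closed symplectic manifolds $M_t$, each containing a ball whose blow-up is $(\tM,\omega_t)$, and $M_0=M$. The inclusions $\tM\setminus E\to M_t$ induce isomorphisms on $H^2$, and the class of $\omega_t$ on $\tM\setminus E$ is constant. So after trivializing the family we have a path of cohomologous forms on $M$. Moser's theorem then identifies every $M_t$ with $(M,\omega)$.
\end{proof}

\begin{lemma}\label{homotopy}
Let $\phi_t$ and $\phi'_t$ be paths of balls which start at $\phi$ and have capacity $c$ at $t=1$. If $\phi_1$ and $\phi'_1$ are isotopic in $\Emb(c,M)$, then the two paths are homotopic through paths which start at $\phi$ and have capacity $c$ at $t=1$.
\end{lemma}

\begin{proof}
First, $\phi_1$ and $\phi_1'$ are joined by a path of balls of capacity $c$. Indeed, after a Hamiltonian isotopy they agree on $B(c)$. Their extensions then differ by a germ $h$ which is the identity on $B(c)$, and $r^{-1}h(rz)$, $\frac12\le r\le1$, joins $h$ to the identity germ.

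Together with $\phi_t$ and $\phi'_t$ this path makes a loop of balls $\psi_s$. The derivatives $d\psi_s(0)$ form a loop in the symplectic frame bundle of $M$. As $M$ is simply connected, the fundamental group of this bundle is generated by $\pi_1(U(n))$. Thus, after precomposing the path of capacity $c$ with a loop of unitary maps, we may assume that the loop of frames bounds a disk. Choose a smooth family of Darboux charts, parameterized by the disk, with these frames as their derivatives at $0$. Let $\chi_s$ be the charts on the boundary.

Now restrict the $\psi_s$ to smaller and smaller balls. Once the capacity is small enough, the formula
$$z\mapsto\chi_s\big(r^{-1}\chi_s^{-1}\psi_s(rz)\big),\qquad 0<r\le1,$$
defines a family of balls which extends smoothly to $r=0$, where it equals $\chi_s$. Hence the loop $\psi_s$ bounds a disk of balls, and this disk is the required homotopy.
\end{proof}

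\subsection{Counting spheres along a path.}

Fix a nonzero class $\beta\in H_2(\tM;\ZZ)$ with $c_1(\beta)=3-n$ and $\tw(\beta)=0$. We call a smooth path of symplectic forms $\omega_t$ on $\tM$ \emph{admissible} if $\omega_0=\tw$ and $\omega_1(\beta)=0$. Choose a smooth path of almost-complex structures $J_t$ tamed by $\omega_t$. Let ${\mathcal M}$ be the space of pairs $(t,u)$, where $u$ is a $J_t$-holomorphic stable map of genus $0$ in class $\beta$ with one marked point, taken up to isomorphism.

By Gromov's theorem ${\mathcal M}$ is compact. It has no points over $t=0,1$, because nonconstant curves have positive area. Its virtual dimension is
$$(2n-6+2c_1(\beta)+2)+1=3.$$
We use the virtual fundamental class of Fukaya--Ono \cite{FO} and Li--Tian \cite{LT} in its version for families, see \cite{LO} and, for a parameter space with no curves over its boundary, \cite{Bu}. Pushing this class forward by the evaluation map $\mathrm{ev}:{\mathcal M}\to\tM$ gives an invariant, of which we need only the following two standard properties.

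\begin{theorem}\label{gw}(\cite{FO}, \cite{LT}, \cite{Bu})
Each admissible path determines a class $I_\beta(\{\omega_t\})\in H_3(\tM;\QQ)$, independent of the choice of $J_t$, such that the following hold.
\begin{enumerate}[i.]
\item $I_\beta$ is unchanged under homotopies through admissible paths.
\item Suppose that every curve in ${\mathcal M}$ is an embedded sphere at which the linearized Cauchy--Riemann operator, with the variation of $t$ included, is surjective. Then $I_\beta=\mathrm{ev}_*[{\mathcal M}]$, where the closed $3$-manifold ${\mathcal M}$ has its canonical orientation.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{criterion}
Let $\omega_t$ and $\omega'_t$ be paths as in Lemma \ref{down} with $[\omega_1]=[\omega_1']=[\tw]$, and let $\phi_t$ and $\phi'_t$ be corresponding paths of balls. If $\phi_1$ and $\phi_1'$ are isotopic, then $I_\beta(\{\omega_t\})=I_\beta(\{\omega'_t\})$.
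\end{proposition}

\begin{proof}
Lemma \ref{homotopy} gives a family of balls $\phi_{s,t}$ over the square. Blow it up and trivialize the resulting bundle, by the identity along $t=0$. We get forms $\omega_{s,t}$ on $\tM$. Along $t=1$ the balls have capacity $c$, so $[\omega_{s,1}]=[\tw]$ and we have a homotopy of admissible paths.

Its two ends are $f_t^*\omega_t$ and $(f'_t)^*\omega'_t$, where $f_t$ and $f'_t$ are isotopies of $\tM$ starting at the identity. The first end is joined to $\omega_t$ by the admissible paths $f_{rt}^*\omega_t$, $0\le r\le1$, and likewise for the second. Now apply Theorem \ref{gw} $(i)$.
\end{proof}

\section{Twisting the symplectic form.}\label{twist}

In this section we assume the hypotheses of Theorem \ref{resonant}. Fix a ball $\phi$ of capacity $c$, with blow-up $(\tM,\tw)$, and put $\beta=A-Ne$. By \eqref{res},
\begin{equation}\label{beta}
\tw(\beta)=0,\qquad c_1(\beta)=3-n,\qquad \beta\cdot E=N.
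\end{equation}
Fix also a class $Z\in H_3(\tM\setminus E;\ZZ)$ of infinite order. Our goal is the following.

\begin{proposition}\label{construct}
For every integer $m\ge1$ there is a path $\omega_t$ as in Lemma \ref{down} with $[\omega_1]=[\tw]$ and $I_\beta(\{\omega_t\})=\pm mZ$.
\end{proposition}

\subsection{The local model.}\label{model}

Let $S=\CC P^1$, with affine coordinate $x$ and the Hermitian metric whose area form is
$$\nu=\frac i2\,\frac{dx\wedge d\bar x}{(1+|x|^2)^2},\qquad \int_S\nu=\pi.$$
Let $K\cong{\mathcal O}(-2)$ be the holomorphic cotangent bundle of $S$, and $V$ the total space of $K\oplus{\mathcal O}(-1)^{\oplus(n-3)}$. Let $C=\CC/i\ZZ$, with coordinate $w=p+iq$. Our model is the complex $n$-fold
$$Y=V\times C,$$
with complex structure $J_Y$ and projection $\pr:Y\to S$. We write $v$ for the component in $K$ and $z=(z_1,\dots,z_{n-3})$ for the other fiber components of $V$. The bundles carry their $SU(2)$-invariant metrics, in which the standard frames $dx$ of $K$ and $(1,x)$ of ${\mathcal O}(-1)$ have squared norms $(1+|x|^2)^2$ and $1+|x|^2$. Let $\theta$ be the tautological holomorphic $1$-form of $K$, given locally by $v\,dx$. Note that $\theta$ vanishes on the fibers of $\pr$.

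For $a\ge0$ and a smooth complex valued function $\sigma$ of $(|v|^2,|z|^2,p)$, define the closed form
$$\Omega_{a,\sigma}=a\,\pr^*\nu+\frac i2\partial\bar\partial\big(|v|^2+|z|^2\big)+dp\wedge dq+d\re(\sigma\theta).$$
For a tangent vector $X$ to $Y$, let $LX$ be the vertical vector in the $K$ direction given by the covector $\langle\,\cdot\,,\pr_*X\rangle$. The map $L$ is complex antilinear and vanishes on vertical vectors. Therefore
$$J^\sigma=J_Y-\bar\sigma L$$
is an almost-complex structure. It makes $\pr$ holomorphic and agrees with $J_Y$ on the fibers.

All of these objects are invariant under $SU(2)$, so pointwise computations may be done over $x=0$. There the frames are unitary to first order, and $d\sigma$ has no $dx$ or $d\bar x$ term. Writing $\omega_F$ for the standard form in the coordinates $(v,z,w)$, we find that over $x=0$
\begin{equation}\label{point}
\Omega_{a,\sigma}=\omega_F+\big(a+2|v|^2+|z|^2\big)\frac i2dx\wedge d\bar x+\re\big(d(\sigma v)\wedge dx\big).
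\end{equation}
We will need two criteria for this form to be symplectic.

\begin{lemma}\label{real}
If $\sigma$ is real, positive, and nondecreasing in $|v|^2$, then $\Omega_{0,\sigma}$ is symplectic.
\end{lemma}

\begin{proof}
Consider $f=\sigma v$ as a function on the fiber over $x=0$. By \eqref{point}, the ratio of $\Omega_{0,\sigma}^n/n!$ to the Euclidean volume form is
$$2|v|^2+|z|^2+\sum_\zeta\left(\Big|\frac{\partial f}{\partial\zeta}\Big|^2-\Big|\frac{\partial f}{\partial\bar\zeta}\Big|^2\right),$$
where $\zeta$ runs over the coordinates $v,z_1,\dots,z_{n-3},w$. As $\sigma$ is real, the terms with $\zeta\ne v$ vanish. With $s=|v|^2$, the remaining term is $(\sigma+s\sigma_s)^2-(s\sigma_s)^2\ge\sigma^2>0$.
\end{proof}

\begin{lemma}\label{tame}
Suppose that the restriction of $d\sigma$ to the fibers of $\pr$ has operator norm at most $\frac14$. Then $\Omega_{a,\sigma}$ tames $J^\sigma$ at every point where $a+|v|^2+|z|^2+|\sigma|^2>0$.
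\end{lemma}

\begin{proof}
Over $x=0$ write $X=(\xi,X')$, where $\xi=dx(X)$ and $X'$ is the fiber component. The vector $J^\sigma X$ is obtained from $iX$ by subtracting $\bar\sigma\bar\xi$ from the $v$ component. Hence
\begin{align*}
\omega_F(X,J^\sigma X)&\ge|X'|^2-|\sigma||\xi||X'|,\\
\re(\sigma\,dv\wedge dx)(X,J^\sigma X)&=|\sigma|^2|\xi|^2,\\
\re(v\,d\sigma\wedge dx)(X,J^\sigma X)&\ge-\tfrac14|v||\xi|\big(2|X'|+|\sigma||\xi|\big).
\end{align*}
The middle term of \eqref{point} contributes $(a+2|v|^2+|z|^2)|\xi|^2$. The three negative terms have total size at most
$$\tfrac12\big(|\sigma|^2|\xi|^2+|X'|^2\big)+\tfrac14\big(|v|^2|\xi|^2+|X'|^2\big)+\tfrac18\big(|v|^2+|\sigma|^2\big)|\xi|^2.$$
It follows that
$$\Omega_{a,\sigma}(X,J^\sigma X)\ge\tfrac14\Big(\big(a+|v|^2+|z|^2+|\sigma|^2\big)|\xi|^2+|X'|^2\Big),$$
which proves the lemma.
\end{proof}

A section of $\pr$ is a triple $(v,z,w)$ in which $v$ is a $(1,0)$-form on $S$.

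\begin{lemma}\label{sections}
A section is $J^\sigma$-holomorphic if and only if
\begin{equation}\label{cr}
\bar\partial v=\bar\sigma\,\nu,\qquad\bar\partial z=0,\qquad\bar\partial w=0,
\end{equation}
where $\sigma$ is evaluated along the section.
\end{lemma}

\begin{proof}
Only the first equation involves $L$. Write the form $v$ as $f\,dx$. At $x=0$ the condition is $df(i\xi)=i\,df(\xi)-\bar\sigma\bar\xi$ for all $\xi$, that is, $2i\,\partial f/\partial\bar x=\bar\sigma$. This is the stated equation at $x=0$, and invariance gives it everywhere.
\end{proof}

\subsection{Placing the model in the blow-up.}

In this subsection $Y$ carries the form $\Omega_{0,1}$. It is the product of a symplectic form on $V$ with $dp\wedge dq$. By \eqref{point}, the fibers of $\pr$ are symplectic and
$$\Lambda=\{v=0,\ z=0,\ p=0\}\cong S^2\times S^1$$
is isotropic. Since $\Omega_{0,1}$ tames $J^1$, which is homotopic to $J_Y$, the zero section $S$ has Chern number $2-2-(n-3)=3-n$ and meets each fiber positively. Choose distinct points $x_1,\dots,x_N\in S$ and let $F$ be the union of the fibers over them.

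We use the $h$-principle in the following form.

\begin{lemma}\label{hp}
Let $\Sigma$ be a closed isotropic submanifold of dimension less than $n$ in a symplectic $2n$-manifold $Y'$, and let $D\subset\Sigma$ be a compact submanifold of codimension $0$. Let $g$ be a symplectic embedding into $\tM$ of a neighborhood of $D$ in $Y'$, and $f:\Sigma\to\tM$ a smooth map equal to $g$ near $D$. Suppose that
\begin{enumerate}[(a)]
\item $f^*\tw$ vanishes in $H^2(\Sigma,D;\RR)$;
\item $dg$ extends from $D$ to a symplectic bundle isomorphism $TY'|_\Sigma\to f^*T\tM$.
\end{enumerate}
Then there is a symplectic embedding of a neighborhood of $\Sigma$ which equals $g$ near $D$ and is arbitrarily $C^0$-close to $f$ on $\Sigma$.
\end{lemma}

\begin{proof}
All changes below are made away from $D$. By general position we may assume that $f$ is an embedding. By $(a)$, on a tubular neighborhood $W$ of its image $\tw$ has a primitive $\lambda$ with $f^*\lambda=0$ near $D$. The map $(f,0)$ into the contact manifold $(W\times\RR,\ker(ds-\lambda))$ is then isotropic near $D$, and by $(b)$ it is covered by an isotropic monomorphism which agrees with its differential near $D$.

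Gromov's $h$-principle for isotropic immersions (\cite{Gr}, see also \cite{CE}, section 7.2) says that such a pair is homotopic, relative to $D$ and with a $C^0$-small change of the underlying map, to an isotropic immersion and its differential. Projecting to $W$ gives an isotropic immersion $f_1$. Local Hamiltonian perturbations make its sheets transverse, and as $2\dim\Sigma<2n$ it is then an embedding.

The homotopy of isotropic monomorphisms lifts to a homotopy of the isomorphism in $(b)$. So $df_1$ extends to a symplectic isomorphism $TY'|_\Sigma\to f_1^*T\tM$ equal to $dg$ near $D$. Extend $f_1$ to a diffeomorphism of neighborhoods with this derivative along $\Sigma$, equal to $g$ near $D$. The Moser--Weinstein argument corrects it to a symplectic embedding, without changing it on $\Sigma$ or near $D$.
\end{proof}

\begin{proposition}\label{place}
There is a symplectic embedding $\Psi:U\to\tM$ of a neighborhood $U$ of $\Lambda$ in $Y$ such that
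$$\Psi^{-1}(E)=U\cap F,\qquad\Psi_*[S]=\beta,\qquad\Psi_*[\Lambda]=Z.$$
\end{proposition}

\begin{proof}
We apply Lemma \ref{hp} twice. First take $Y'=V\times\CC$ and $\Sigma=S\times\{0\}$. All symplectic submanifolds of codimension $2$ are locally isomorphic. So we can embed small neighborhoods of the points $x_j\in\Sigma$ disjointly and symplectically in $\tM$, in such a way that the preimage of $E$ is the fiber over $x_j$. Call this embedding $g$, and let $D$ be a union of small disks around the $x_j$.

As $\tM\setminus E$ is simply connected, $g|_D$ extends to a map $f$ sending the rest of $\Sigma$ into $\tM\setminus E$. It has intersection number $N$ with $E$. By \eqref{beta} its class differs from $\beta$ by an element of $H_2(\tM\setminus E)=\pi_2(\tM\setminus E)$, so we can choose the extension to represent $\beta$. The map $H^2(\Sigma,D)\to H^2(\Sigma)$ is an isomorphism. Thus the obstructions to $(a)$ and $(b)$ are $\tw(\beta)$ and $c_1(\beta)-(3-n)$, and both vanish. Lemma \ref{hp} gives a symplectic embedding of a neighborhood of $\Sigma$. Since it is $C^0$-close to $f$ on $\Sigma$, after shrinking the neighborhood the preimage of $E$ consists exactly of the fibers over the $x_j$.

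A sufficiently thin annulus $\{|p|<r\}\subset C$ has an area preserving embedding into any given disk around $0\in\CC$. Composing, we get a symplectic embedding $g'$ of a neighborhood of $\Lambda$ in $Y$ which has the first two required properties. It has $g'_*[\Lambda]=0$, because $g'|_\Lambda$ extends over $S^2\times D^2$.

Now take $Y'=Y$ and $\Sigma=\Lambda$, which is allowed since $3<n$. Let $D$ be the complement of the interior of a closed $3$-ball in $\Lambda\setminus F$. The Hurewicz map $\pi_3\to H_3$ is onto for simply connected spaces. So we can change $g'|_\Lambda$ on this $3$-ball, keeping its image in $\tM\setminus E$, to get a map $f$ representing $Z$. Condition $(a)$ holds because $H^2(\Lambda,D;\RR)=0$, and $(b)$ holds because $\pi_2(\mathrm{Sp}(2n,\RR))=0$. Lemma \ref{hp} gives $\Psi$, and as before no new intersections with $E$ appear on a small enough neighborhood.
\end{proof}

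\subsection{The path and its moduli space.}

We now prove Proposition \ref{construct}. Identify $U$ with its image under $\Psi$. Choose $\epsilon>0$ so that the compact sets
$$U_r=\{|v|^2\le r\epsilon,\ |z|^2\le r\epsilon,\ |p|\le r\epsilon\}$$
lie in $U$ for $r\le5$. For $k=1,3$ let $\chi_k:[0,\infty)\to[0,1]$ be a nonincreasing smooth function, equal to $1$ on $[0,k\epsilon]$ and to $0$ near $[(k+1)\epsilon,\infty)$.

Let $\tau$ be a closed $2$-form on $\tM$ representing $\pi/N$ times the Poincar\'e dual of $E$. Then $\tau(\beta)=\pi$. Since $H_2(U_5)$ is generated by $[S]$, the form $\tau-\pr^*\nu$ is exact on $U_5$. We may therefore assume that $\tau=\pr^*\nu$ on $U_4$.

The path has two stages. The first makes $\sigma$ small near $\Lambda$. For a constant $\delta\in(0,1)$ to be chosen, replace $\tw=\Omega_{0,1}$ on $U_4$ by $\Omega_{0,\sigma}$, where
$$\sigma=1-\lambda\,\chi_3(|v|^2)\chi_3(|z|^2)\chi_3(|p|),\qquad 0\le\lambda\le1-\delta.$$
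By Lemma \ref{real} this is a path of symplectic forms on $\tM$, all in the class $[\tw]$. Its endpoint $\omega'$ equals $\Omega_{0,\delta}$ on $U_3$.

The second stage makes $\sigma$ wind $m$ times around $0$. Choose $m$ disjoint closed intervals of equal length in $(-\epsilon/2,\epsilon/2)$, with centers $p_1,\dots,p_m$. Define $\gamma:\RR\to S^1$ by $\gamma(p)=\exp(2\pi i\,h(p-p_k))$ on the $k$th interval and $\gamma=1$ elsewhere. Here $h$ is smooth and nondecreasing, equals $0$ and $1$ near the two ends of its interval, and has $h(0)=\frac12$ and $h'(0)>0$. Put
$$\sigma_t=\delta\Big(1+t\,\chi_1(|v|^2)\chi_1(|z|^2)\big(\gamma(p)-1\big)\Big),\qquad0\le t\le1.$$
The function $\sigma_t-\delta$ is supported in the interior of $U_2$, and
\begin{equation}\label{inner}
\sigma_t=\delta\big(1-t+t\gamma(p)\big)\quad\text{on }U_1.
\end{equation}
The right hand side of \eqref{inner} vanishes exactly when $t=\frac12$ and $p$ is one of the $p_k$. Fix $\delta$ so small that all $\sigma_t$ satisfy the derivative bound of Lemma \ref{tame}. For $a\ge0$ define closed forms on $\tM$ by
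$$\omega^a_t=\omega'+d\re\big((\sigma_t-\delta)\theta\big)+a\,t(1-t)\,\tau.$$
On $U_3$ we have $\omega_t^a=\Omega_{at(1-t),\sigma_t}$.

By Lemma \ref{tame}, $\omega'$ tames $J^\delta$ on $U_3$. Extend $J^\delta$ from a neighborhood of $U_2$ to an $\omega'$-tame structure $J$ on $\tM$. Let $J_t$ equal $J^{\sigma_t}$ on $U_2$ and $J$ elsewhere. Note that $J_t$ does not depend on $a$.

\begin{lemma}\label{forms}
For small $a>0$ and all $t$, the form $\omega_t^a$ tames $J_t$. The forms in both stages are nondegenerate on $E$.
\end{lemma}

\begin{proof}
Outside the interior of $U_2$ we have a small perturbation of the tame pair $(\omega',J)$. On $U_2$ we use Lemma \ref{tame}. Its positivity condition is clear for $0<t<1$. For $t=0,1$ it holds because $|\sigma_t|=\delta$ along $\{v=0,z=0\}$.

The set $E\cap U$ lies in fibers of $\pr$, on which $\theta$ vanishes. So the first stage does not change the form on $E$, and $\omega_t^a|_E=(\tw+at(1-t)\tau)|_E$ is nondegenerate for small $a$.
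\end{proof}

\begin{lemma}\label{confine}
Every $J_t$-holomorphic stable map in class $\beta$ has image in $U_1$.
\end{lemma}

\begin{proof}
By Lemma \ref{tame}, the form $\omega^0_t$ tames $J_t$ except when $t=\frac12$, at the points of the submanifolds
$$\Lambda_k=\{v=0,\ z=0,\ p=p_k\}\subset U_{1/2}.$$
Fix a Riemannian metric on $\tM$. By compactness there is a $\kappa>0$ such that $\omega_t^a(X,J_tX)\ge\kappa|X\wedge J_tX|$ outside $U_{3/4}$, for all $t$ and all small $a\ge0$. By the monotonicity lemma for the compact family $J_t$, there is an $\hbar>0$ such that a nonconstant closed $J_t$-holomorphic curve passing through a point outside $U_1$ has Riemannian area at least $\hbar$ outside $U_{3/4}$. Neither constant depends on $a$.

By Lemma \ref{forms}, $\omega_t^a$ is nonnegative on every part of a $J_t$-holomorphic curve. So a stable map in class $\beta$ which is not contained in $U_1$ would give
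$$\kappa\hbar\le\omega_t^a(\beta)=\pi a\,t(1-t)$$
for all small $a>0$, which is impossible.
\end{proof}

\begin{lemma}\label{curves}
The $J_t$-holomorphic stable maps of genus $0$ in class $\beta$ are the spheres
$$\{v=0,\ z=0,\ w=p_k+iq\},\qquad 1\le k\le m,\quad q\in\RR/\ZZ,$$
at $t=\frac12$. At each of them the linearized operator, with the variation of $t$ included, is surjective.
\end{lemma}

\begin{proof}
By Lemma \ref{confine} such a map lies in $U_1$. As $\beta$ has infinite order, the map represents $[S]$ in $H_2(U_1)=\ZZ[S]$. The projection $\pr$ is holomorphic, so one component has degree $1$ over $S$ and the others lie in fibers. The fibers contain no nonconstant holomorphic spheres, and with at most one marked point stability excludes constant components. Thus the curve is a section, and satisfies \eqref{cr} with $\sigma_t$ given by \eqref{inner}.

The bundle ${\mathcal O}(-1)$ has no nonzero holomorphic sections, so $z=0$. Also $w$ is constant, and hence so is $\sigma_t$ along the section. Since $\bar\partial v=dv$ is exact, integrating the first equation over $S$ gives $\sigma_t=0$. Therefore $t=\frac12$ and $p=p_k$ for some $k$. Finally $v$ is a holomorphic $1$-form on $S$, so $v=0$. Conversely all the listed spheres solve \eqref{cr}.

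The operator $\bar\partial$ on $TS$ is surjective, so it is enough to check surjectivity in the vertical directions. The linearization of \eqref{cr} is
$$(\dot t,\dot v,\dot z,\dot w)\mapsto\Big(\bar\partial\dot v-\big(\dot t\,\partial_t\bar\sigma_t+\re(\dot w)\,\partial_p\bar\sigma_t\big)\nu,\ \bar\partial\dot z,\ \bar\partial\dot w\Big).$$
The last two components are onto because $H^1({\mathcal O}(-1))=H^1({\mathcal O})=0$. The forms $\bar\partial\dot v$ are exactly the complex $2$-forms of integral zero. At $(t,p)=(\frac12,p_k)$ we have
$$\partial_t\sigma_t=-2\delta,\qquad\partial_p\sigma_t=-\pi i\delta\,h'(0).$$
These span $\CC$ over $\RR$, so $\dot t$ and the constant functions $\dot w$ fill the remaining two dimensions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{construct}]
Fix a small $a>0$ and follow the first stage by $\omega^a_t$, reparameterizing near the junction to get a smooth path. By Lemma \ref{forms} this path satisfies the hypotheses of Lemma \ref{down}, and it ends in the class $[\tw]$. During the first stage $\beta$ has area zero, so there are no curves for any choice of tame structures. During the second stage we use $J_t$.

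By Lemma \ref{curves}, the space ${\mathcal M}$ is regular and has $m$ components, which $\mathrm{ev}$ maps diffeomorphically onto $\Lambda_1,\dots,\Lambda_m$. Translation in $p$ carries a neighborhood of $\Lambda_1$ to a neighborhood of $\Lambda_k$ and preserves the family $J_t$ there. Hence it preserves the canonical orientations, and the components all contribute with the same sign. Each $\Lambda_k$ is a translate of $\Lambda$, so Theorem \ref{gw} $(ii)$ gives $I_\beta=\pm m\Psi_*[\Lambda]=\pm mZ$.
\end{proof}

\section{Nonisotopic balls.}\label{final}

\subsection{The proofs of Theorems \ref{resonant} and \ref{main}.}

\begin{proof}[Proof of Theorem \ref{resonant}]
For each $m\ge1$ apply Lemma \ref{down} to the path of Proposition \ref{construct}. The resulting path of balls ends at some $\phi^m\in\Emb(c,M)$. If $\phi^m$ and $\phi^{m'}$ are isotopic, then Proposition \ref{criterion} gives $mZ=\pm m'Z$ in $H_3(\tM;\QQ)$. As $Z$ is nonzero in this group, $m=m'$.
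\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let ${\mathcal C}$ be the set of $c\in(0,w(M))$ for which \eqref{res} has a solution. We claim that ${\mathcal C}$ is dense in this interval. By linear independence, $d>0$ and there is an integral class $A'$ with $c_1(A')=0$ and $\omega(A')>0$. Since $\gcd(d,n-1)$ divides $2$, there are arbitrarily large $N$ for which $d$ divides $(n-1)(N-1)+2$. For such an $N$ choose a class $A_N$ with this Chern number. The classes $A_N+kA'$ show that ${\mathcal C}$ contains every term of the progression
$$\frac{\omega(A_N)+k\,\omega(A')}{N},\qquad k\in\ZZ,$$
which lies in $(0,w(M))$. The step $\omega(A')/N$ is arbitrarily small, and the claim follows.

Fix $\ell\ge1$. For $c\in{\mathcal C}$, Theorem \ref{resonant} gives $\ell$ pairwise nonisotopic embeddings of $B(c)$. They all extend to $B(c+\eta)$ for some $\eta=\eta(c,\ell)>0$. For $c<c'<c+\eta$ the restrictions of these extensions to $B(c')$ are pairwise nonisotopic, since an isotopy could be restricted to $B(c)$. Hence $\Emb(c',M)$ has at least $\ell$ path components for all $c'$ in
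$$O_\ell=\bigcup_{c\in{\mathcal C}}\big(c,c+\eta(c,\ell)\big).$$
This set is open and dense in $(0,w(M))$. The intersection of the $O_\ell$ is the required residual set, and it is dense by Baire's theorem.
\end{proof}

Since $B(c)$ lies in the interior of $B(c')$, the same proof gives Theorem \ref{main} for embeddings of open balls.

\subsection{Some examples.}

\begin{proof}[Proof of Corollary \ref{quintic}]
By the Lefschetz hyperplane theorem, $Q$ is simply connected and $H_2(Q;\ZZ)$ is generated by a class $A'$ of area $1$. Also $c_1(Q)=0$ and $b_3(Q)=204$. Let $A''$ be the class of one of the $\CC P^1$ factors, so that $\omega(A'')=1$ and $c_1(A'')=2$. Then $d=2$, the classes $c_1$ and $[\omega]$ are independent, and Theorem \ref{main} applies.

If $c=k/N$ with $N$ odd, put $j=1+(n-1)(N-1)/2$. The class $A=(k-j)A'+jA''$ satisfies \eqref{res}, and so Theorem \ref{resonant} applies.
\end{proof}

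There are also Fano examples. A smooth cubic threefold $X$ is simply connected and has $b_3(X)=10$, and its first Chern class is twice the hyperplane class. So Theorem \ref{main} applies to every K\"ahler form on $X\times(\CC P^1)^{n-3}$, $n\ge4$, whose class is not proportional to $c_1$.

\end{document}
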